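\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\Fr}{\mathrm{Fr}\,}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator*{\hocolim}{hocolim}
\title{Contactomorphism groups of tight $3$-manifolds\\ satisfy a Madsen--Weiss theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Madsen and Weiss found the stable homology of the diffeomorphism groups of surfaces, and Hatcher announced a similar result for connected sums of copies of $S^1\times S^2$. We solve the corresponding problem for contactomorphisms of the tight structures on these sums: the stable homology is that of $Q_0(BU(2)_+)$. A version of the theorem holds for sums of arbitrary tight contact $3$-manifolds.
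\end{abstract}

\tableofcontents

\section{Introduction}

All contact structures in this paper are cooriented, and contactomorphisms preserve the coorientation. The manifold $W_g=\#_g\,S^1\times S^2$ carries exactly one tight contact structure up to contactomorphism, by theorems of Y.~Eliashberg and V.~Colin, see \cite{El92,Co97}.

Write $M^\circ$ for the complement of an open Darboux ball in a closed contact $3$-manifold $M$, and $\Cont_\p(M^\circ)$ for the topological group of its contactomorphisms which are the identity near the boundary. Extension by the identity gives maps $\Cont_\p(M^\circ)\to\Cont_\p((M\#M')^\circ)$. As usual, $Q_0(X_+)$ denotes the base point component of $Q(X_+)=\Omega^\infty\Sigma^\infty X_+$.

\begin{thm}\label{thm:main}
There is a map
$$\hocolim_{g\to\infty}B\Cont_\p(W_g^\circ)\longrightarrow Q_0(BU(2)_+)$$
which induces an isomorphism in integral homology.
\end{thm}

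This determines the stable characteristic classes of bundles with fiber the tight $W_g^\circ$, and gives a contact analog of Mumford's conjecture.

\begin{cor}\label{cor:main}
The rational cohomology of $\hocolim_g B\Cont_\p(W_g^\circ)$ is a polynomial algebra on classes $\kappa_{a,b}$ of degree $2a+4b$, where $a,b\geq0$ and $a+b>0$.
\end{cor}

Indeed, $H^*(Q_0(BU(2)_+);\Q)$ is the free graded commutative algebra on the part of positive degree of $H^*(BU(2);\Q)=\Q[c_1,c_2]$.
\medskip

Other summands can be allowed as well. Call a class $\CC$ of closed connected tight contact $3$-manifolds {\em saturated} if it contains $S^1\times S^2$, and if $M\#M'$ belongs to $\CC$ exactly when both $M$ and $M'$ do. The smallest such class is $\{W_g\}_{g\geq 0}$, and the largest one consists of all tight manifolds.

\begin{thm}\label{thm:general}
Let $\CC$ be a saturated class, and $M_1,M_2,\dots$ a sequence in $\CC$ in which every prime member of $\CC$ other than $S^3$ occurs infinitely often. Then there is an integral homology equivalence
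$$\hocolim_{n\to\infty}B\Cont_\p\big((M_1\#\cdots\#M_n)^\circ\big)\longrightarrow Q_0\Big(\big(\textstyle\coprod_P B\Cont(P)\big)_+\Big),$$
where $P$ runs over the contactomorphism classes of irreducible members of $\CC$, including $S^3$.
\end{thm}

Both theorems concern the limit. We do not obtain a range of degrees in which the limit is attained at a finite stage.

The homotopy type of $\Cont(W_g)$ is known for $g=0$ from the work of Eliashberg and N.~Mishachev \cite{EM21}, and for $g=1$ from that of E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas \cite{FMP}, which followed the study of isotopy classes by F.~Ding and H.~Geiges \cite{DG10}. Parametric gluing theorems for spaces of tight structures were proved in \cite{FMP}, and by Fern\'andez and J.~Mu\~noz-Ech\'aniz in \cite{FM25}. To our knowledge, the stable homology of these groups had not been computed, even rationally.

The models for Theorem \ref{thm:main} are the theorem of I.~Madsen and M.~Weiss \cite{MW07} and that of S.~Galatius \cite{Ga11} on automorphisms of free groups. Its smooth counterpart, with $SO(4)$ in place of $U(2)$, was announced by A.~Hatcher \cite{Ha12}. For the relation between prime decompositions and moduli spaces of smooth $3$-manifolds see the paper \cite{BBS26} by R.~Boyd, C.~Bregman and J.~Steinebrunner. None of the results in this paragraph is used below.

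\subsubsection*{Outline of the argument}

Following U.~Tillmann \cite{Ti97} and \cite{GMTW09}, we pass through a cobordism category. Its objects are unions of standard convex spheres, and its morphisms are tight contact manifolds. The necessary facts from contact geometry are collected in Section \ref{sec:spheres}. The category is defined in Section \ref{sec:cob}, where we adapt the surgery of \cite[Section 6]{GMTW09} to show that one may require every component of a morphism to have outgoing boundary, see Proposition \ref{prop:positive}.

The second step is Proposition \ref{prop:thin}, by which only cobordisms without essential spheres matter for the classifying space. It has the form of Quillen's d\'evissage \cite{Qu73}, and rests on surgery along innermost discs, as in Hatcher's work \cite{Ha95} on sphere complexes.

The third step, Proposition \ref{prop:cancel}, computes what remains and takes the place of the usual scanning argument. The nerve of a cobordism category is a free $E_\infty$-space in each degree, a point of view developed by S.~Barkan and Steinebrunner in \cite{BS22}. We show that all the generators cancel, except for closed irreducible manifolds. The cancellation uses the contractibility of the contactomorphism group of the ball.

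Finally, Proposition \ref{prop:holes} says that the stable homology does not depend on the number of boundary spheres. For free groups this is the theorem of \cite{HV04}. Our proof needs no complexes of spheres or arcs, and derives the statement from the polynomial behavior of the homology of configuration spaces. The four steps are put together in Section \ref{sec:proof}.

\section{Spheres in tight contact manifolds}\label{sec:spheres}

\subsection{Standard spheres and balls}

Consider the standard contact sphere $S^3\subset\C^2$, with coordinates $(x_1+iy_1,x_2+iy_2)$. Put $\Sigma=S^3\cap\{y_2=0\}$ and $D_\pm=S^3\cap\{\pm y_2\geq0\}$, and coorient $\Sigma$ from $D_-$ to $D_+$. The hyperbolic automorphisms of the unit ball with fixed points $(0,\pm i)$ define a contact flow transverse to $\Sigma$. Thus $\Sigma$ is convex, and each $D_\pm$ is a Darboux ball which this flow, or its inverse, contracts to a point.

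A {\em standard sphere} in a contact manifold is the germ along $\Sigma$ of a contact embedding of a neighborhood of $\Sigma$. A {\em standard ball} is the germ of a contact embedding along $D_-$ or $D_+$. In particular, standard spheres are parametrized and cooriented. We use the following known results. Here and below, equivalences and contractibility are understood in the weak sense.

\begin{prop}\label{prop:known}
\begin{itemize}
\item[a)] Any tubular neighborhood of a cooriented embedded sphere in a tight manifold contains a standard sphere which is isotopic to it in that neighborhood, as a cooriented surface.
\item[b)] The space of ordered $n$-tuples of disjoint standard balls in the interior of $(X,\xi)$ is equivalent, via the $1$-jets at the centers, to the space of ordered $n$-tuples of distinct points equipped with unit vectors in $\xi$. Isotopies of such tuples extend to compactly supported contact isotopies.
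\item[c)] Each of $S^3$ and $S^1\times S^2$ has a unique tight structure up to contactomorphism. A contact connected sum is tight if and only if both summands are tight.
\item[d)] The groups $\Cont_\p(D_\pm)$ are contractible.
\end{itemize}
\end{prop}

Part a) combines Giroux's approximation and flexibility theorems \cite{Gi91} with the connectedness of the dividing set of a tight convex sphere, see \cite[Section 4.8]{Ge08}. Part b) is the contact disc theorem with parameters, see \cite[Section 2.6]{Ge08} and \cite{FMP}. Part c) is contained in \cite{El92,Co97}. For d), note that $\Int D_\pm$ is contactomorphic to the standard $\R^3$, see \cite{El93}. The group of compactly supported contactomorphisms of the latter is contractible by the theorems of Eliashberg--Mishachev \cite{EM21} and Hatcher \cite{Ha83}.

By b) and d), the group $\Cont(S^3)$ is equivalent to the unit circle bundle of the contact structure. Since $U(2)$ acts simply transitively on this bundle,
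\begin{equation}\label{eq:U2}
\Cont(S^3)\simeq U(2).
\end{equation}

\subsection{Pieces}

Fix a saturated class $\CC$. A {\em piece} is the complement of the interiors of finitely many, possibly zero, disjoint standard balls in a manifold from $\CC$. We remember the germs of the parametrizations along its boundary. A boundary sphere is {\em incoming} if the removed ball is a copy of $D_-$, and {\em outgoing} if it is a copy of $D_+$. Gluing the balls back gives the {\em capping} of the piece.

\begin{lemma}\label{lm:pieces}
\begin{itemize}
\item[(i)] Two pieces with contactomorphic cappings are isomorphic, by an isomorphism realizing any given bijections between their incoming spheres and between their outgoing spheres.
\item[(ii)] Gluing outgoing spheres to incoming spheres, and cutting along disjoint standard spheres, transform unions of pieces into unions of pieces.
\end{itemize}
\end{lemma}

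\begin{proof}
Claim (i) follows from Proposition \ref{prop:known}b). On cappings, gluing two different pieces is the connected sum. If two spheres of one piece are glued, then by (i) we can place the two removed balls in a Darboux ball in a standard way, and the result is the connected sum with the tight $S^1\times S^2$. Cutting is inverse to these operations. Hence (ii) holds because $\CC$ is saturated.
\end{proof}

In particular, a piece diffeomorphic to a ball is isomorphic to $D_-$ or to $D_+$.

\subsection{Families}\label{sec:families}

We model all spaces by simplicial sets whose $k$-simplices are smooth families over $\Delta^k$. For objects with automorphisms such families form a groupoid, and the {\em moduli space} is the realization of the resulting simplicial groupoid. By Gray's theorem a family of pieces over $\Delta^k$ is trivial. Consequently, the moduli space of pieces with labeled boundary is $\coprod_X B\Cont_\p(X)$. Likewise, the moduli space of pieces carrying additional spheres or balls is a union of homotopy quotients. The map which forgets the additional data has as its homotopy fiber over $X$ the space of such data in $X$.

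Cutting and gluing are natural in families and associative up to canonical isomorphism, so they define homotopy coherent diagrams of moduli spaces. Categories are understood as $\infty$-categories, and are presented by Segal spaces. Recall that the edgewise subdivision $Z_{2\bullet+1}$ of a simplicial space $Z_\bullet$ has the same realization as $Z_\bullet$. If $Z_\bullet$ is the nerve of a category, then its subdivision is the nerve of the twisted arrow category.

Twice we shall replace a simplicial space by a discrete one; compare \cite[Section 6]{GRW14}.

\begin{lemma}\label{lm:discrete}
Let $Z_\bullet$ be a simplicial space of smooth families of objects without automorphisms, and $\DD$ a simplicial set. Suppose we are given a relation between points $a\in Z_p$ and simplices $b\in\DD_q$, which is preserved by the simplicial operators in both variables, and which for fixed $b$ is an open condition in every family of points $a$. Assume that
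\begin{itemize}
\item[(i)] for each $a$, the simplices related to $a$ form a contractible simplicial set;
\item[(ii)] for each $b$, the simplicial subspace of points related to $b$ has contractible realization.
\end{itemize}
Then $|Z_\bullet|\simeq|\DD|$.
\end{lemma}

\begin{proof}
Let $R_{p,q}$ be the space of related pairs. By (ii), the projection $|R_{\bullet,q}|\to\DD_q$ is an equivalence. The space $|R_{p,\bullet}|$ is the homotopy colimit of a diagram of open subsets of $Z_p$, indexed by the simplices of $\DD$. By (i), the members which contain a given point form a contractible subcategory. Hence $|R_{p,\bullet}|\to Z_p$ is an equivalence by the nerve theorem for open covers \cite[Theorem A.3.1]{Lu}. That theorem is proved by subdividing simplices, and so applies equally to smooth ones. It remains to realize in the second direction.
\end{proof}

\section{The category of tight cobordisms}\label{sec:cob}

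\subsection{Chains}

A {\em diagram of height} $p$ consists of finitely many pieces, each with a {\em level} in $\{0,\dots,p+1\}$, and finitely many formal {\em strands}. The source of a strand is either an outgoing sphere of a piece or is {\em loose}. Its target is either an incoming sphere or is loose. We require that
\begin{itemize}
\item[-] every boundary sphere is an end of exactly one strand, and this end is given the level of the piece;
\item[-] every loose end is given the level $0$ or $p+1$;
\item[-] the level of the source of a strand does not exceed that of its target.
\end{itemize}
A diagram is a {\em $p$-chain} if all its pieces have levels in $\{1,\dots,p\}$ and the level strictly increases along every strand. Any diagram has a {\em reduction}, which is a $p$-chain. To form it, first delete the pieces of levels $0$ and $p+1$, leaving loose ends in their place. Then erase each strand whose ends have equal levels, and glue together the spheres at its ends, if there are any.

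Let $N_p$ be the moduli space of $p$-chains. A monotone map $\theta:[q]\to[p]$ acts on levels by the monotone map
\begin{equation}\label{eq:levels}
i\longmapsto\min\{r:\theta(r)\geq i\},
\end{equation}
where $\min\varnothing=q+1$. Followed by reduction, this defines $\theta^*:N_p\to N_q$.

The simplicial space $N_\bullet$ is a Segal space, because a $p$-chain is the same as a sequence of $p$ composable $1$-chains. We denote the corresponding category by $\Cob$. Its objects are finite sets, to be thought of as sets of copies of $\Sigma$. A morphism is a union of pieces and of strands with two loose ends, the latter serving as identities. Disjoint union makes $N_\bullet$ a simplicial $E_\infty$-space.

Call a chain {\em positive} if each of its pieces has an outgoing sphere. When several pieces of a chain are glued by a simplicial operator, the outgoing spheres of a highest one remain on the boundary. Hence positive chains form a simplicial subspace $N^+_\bullet$, the nerve of a subcategory $\Cob^+$.

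\subsection{Making chains positive}

\begin{prop}\label{prop:positive}
The inclusion $|N^+_\bullet|\to|N_\bullet|$ is an equivalence.
\end{prop}

A {\em marking} of a $p$-chain $c$ is a finite set of {\em marks}, each with a level in $\{0,\dots,p+1\}$. A mark of level $i\in\{1,\dots,p\}$ is a standard ball $D_-$ in the interior of a piece of level $i$, and these balls are disjoint. Marks of levels $0$ and $p+1$ carry no further data. Markings and their inclusions form a category $\UU(c)$. Let $\UU^+(c)$ be the full subcategory of markings which meet every piece without outgoing spheres.

\begin{lemma}\label{lm:marks}
The classifying spaces of $\UU(c)$ and $\UU^+(c)$ are contractible.
\end{lemma}

\begin{proof}
Each of these categories is a product, with a factor for each piece and for each of the two extreme levels. A factor either has the empty set as an initial object, or is the category of non-empty sets of disjoint standard balls in a piece $X$.

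In the second case we replace balls by framed points, using Proposition \ref{prop:known}b). Apply Lemma \ref{lm:discrete}, taking for $\DD$ the nerve of the discrete poset of non-empty finite subsets of $\Int X$, and for the relation the disjointness of all the sets involved. The poset is directed, and remains so if finitely many points of $X$ are forbidden. Thus $\DD$ is contractible and (i) holds. For (ii), finitely many compact families of configurations which avoid a non-empty finite set $F$ also avoid some point $x\notin F$ close to $F$. Give $x$ a framing. The inclusions $U\subset U\cup\{x\}\supset\{x\}$ then contract these families.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:positive}]
Let $Y_{p,q}$ be the moduli space of $p$-chains $c$ with a flag of markings
$$V_q\subset\dots\subset V_0\subset U_0\subset\dots\subset U_q.$$
In the variable $q$ this is an edgewise subdivision. The operators in the variable $p$ act on the levels of marks by \eqref{eq:levels}, and a mark forgets its ball when its piece is deleted. Define $Y^+_{p,q}\subset Y_{p,q}$ by the condition $V_q\in\UU^+(c)$. This is a bisimplicial subspace, since a glued piece without outgoing spheres has a constituent without outgoing spheres. By Lemma \ref{lm:marks}, forgetting the marks gives equivalences
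$$|Y^+_{\bullet,\bullet}|\longrightarrow|N_\bullet|,\qquad |Y_{\bullet,\bullet}|\longrightarrow|N_\bullet|.$$
Hence the inclusion $|Y^+|\to|Y|$, and the section $|N|\to|Y|$ given by empty markings, are equivalences as well.

We assign to each mark $u\in U_q$ a {\em time} $j\in\{0,\dots,q+1\}$. If $u\in V_0$, then $j$ is the least $r$ with $u\notin V_r$, or $q+1$ if there is no such $r$. If $u\notin V_0$, then $j$ is the least $r$ with $u\in U_r$. The operators in $q$ act on times by \eqref{eq:levels}. A mark leaves $V_0$ when its time becomes $0$, and a mark outside $V_0$ is forgotten when its time becomes $q+1$.

Fix a piece $K$ with capping $S^3$ and two ordered boundary spheres, both outgoing. Given a point of $Y_{p,p}$, we modify its chain at each mark $u$, of level $i$ and time $j$, as follows.
\begin{itemize}
\item[-] Remove the interior of the ball of $u$, and add a first strand whose target is the new incoming sphere. If $i\in\{0,p+1\}$, the target is a loose end of level $i$.
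\item[-] Add a second strand with a loose target of level $p+1$.
\item[-] If $u\in V_0$, let the two strands start on a copy of $K$ of level $\min(i,j)$.
\item[-] If $u\notin V_0$, let the first strand start on a copy of $D_-$ of level $\min(i,j)$, and the second on a copy of $D_-$ of level $j$.
\end{itemize}
Reducing this diagram we get a map $\Phi:Y_{p,p}\to N_p$.

This map is simplicial. Indeed, the maps \eqref{eq:levels} preserve minima. For $j=0$ the added pieces are deleted, so the last two rules give the same reduction. If $u\notin V_0$ and $j=p+1$, then reduction deletes the second ball with its strand, and either deletes the first one or glues it back in its place. So such a mark leaves no trace.

The map $\Phi$ is the identity on unmarked chains, and therefore $\Phi:|Y|\to|N|$ is an equivalence. It sends $Y^+_{p,p}$ into $N^+_p$. In fact, all added pieces have outgoing spheres, and a mark from $V_p$ has time $p+1$, so it attaches a copy of $K$ to its own piece and provides that piece with an outgoing sphere.

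Let $\Phi^+:|Y^+|\to|N^+|$ be the restriction. It has a section, given by empty markings, and its composition with $|N^+|\to|N|$ is an equivalence. Thus $\Phi^+$ has both a right and a left homotopy inverse. It follows that $\Phi^+$ is an equivalence, and then so is $|N^+|\to|N|$.
\end{proof}

\section{Reduction to thin chains}\label{sec:thin}

A compact $3$-manifold bounded by spheres is {\em thin} if each of its components becomes irreducible when capped by balls. The sphere $S^3$ counts as irreducible. A compact submanifold of codimension $0$ in a thin manifold, if it is bounded by spheres, is again thin.

Call a chain thin if the manifold obtained by gluing all its pieces along the strands is thin. Thin chains form a simplicial subspace $T_\bullet\subset N_\bullet$.

\begin{prop}\label{prop:thin}
The inclusion $|T_\bullet|\to|N_\bullet|$ is an equivalence.
\end{prop}

\subsection{The complex of regions}

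Let $W$ be a compact orientable $3$-manifold bounded by spheres. A {\em region} in $W$ is a compact submanifold $B$ of codimension $0$ whose frontier $\Fr B$ is a union of spheres disjoint from $\p W$. In this section frontiers and interiors are taken in the topology of $W$. In particular, $\varnothing$ and $W$ are regions. For distinct regions we write $B<B'$ if $B\subset\Int B'$.

Let $\DD(W)$ be the ordered simplicial complex whose simplices are the sequences $B_0<\dots<B_q$ for which the {\em layer} $\ol{B_q\setminus B_0}$ is thin. Its set of vertices is discrete.

\begin{lemma}\label{lm:regions}
The complex $\DD(W)$ is contractible.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be a finite subcomplex. By the prime decomposition theorem there is a finite union $\sigma$ of disjoint spheres in $W\setminus\p W$ which cuts $W$ into a thin manifold. We can take $\sigma$ transverse to the frontiers of all vertices of $\mathcal K$.

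We deform $\mathcal K$ by moves of the following kind. Suppose that $B$ is a vertex, and $B^*$ is a region such that $\tau\cup\{B^*\}$ is a simplex of $\DD(W)$ for every simplex $\tau\ni B$ of $\mathcal K$. Then the inclusion of $\mathcal K$ is homotopic to the map which replaces $B$ by $B^*$, and it suffices to contract the image of that map.

{\bf Step 1.} {\em We can make all frontiers disjoint from $\sigma$.}

Consider all the discs in $\sigma$ bounded by circles of intersection with frontiers of vertices. Choose one, $\Delta$, which is minimal under inclusion, and let $\p\Delta\subset\Fr B$. The frontier of a neighbor of $B$ is disjoint from $\Fr B$. By minimality it is then disjoint from $\Delta$, and also $\Delta\cap\Fr B=\p\Delta$.

If $\Delta\subset B$, we obtain $B^*$ by removing from $B$ a small regular neighborhood of $\Delta\cup\Fr B$. Otherwise we add such a neighborhood to $B$. In either case $\Fr B^*$ is a union of spheres, and it meets $\sigma$ in fewer circles than $\Fr B$ does. Since $\Delta$ is connected, it lies outside every neighbor $B'<B$, and inside the interior of every neighbor $B'>B$. Hence $B^*$ can be inserted next to $B$ in any simplex $\tau\ni B$ of $\mathcal K$.

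The layer of $\tau$ either does not change, or acquires collars of spheres and one $2$-handle attached along a circle on a boundary sphere. Such a handle only adds a puncture to one component, so the layer stays thin. Thus the move is allowed, and we conclude by induction on the total number of circles.

{\bf Step 2.} {\em We can make all vertices contain $\sigma$ in their interiors.}

Let $\sigma_0$ be a component of $\sigma$. Every vertex now either contains $\sigma_0$ in its interior or misses it. Let $B$ be maximal among the vertices which miss $\sigma_0$, and let $B^*$ be a small regular neighborhood of $B\cup\sigma_0$. Every neighbor $B'>B$ contains $\sigma_0$, so $B'>B^*$. Layers can only acquire collars of spheres. Hence the move is allowed. It keeps the frontiers disjoint from $\sigma$, and finitely many such moves complete the step.

After these two steps we can add the vertex $W$ to every simplex, because the resulting layer is disjoint from $\sigma$, and hence thin. So the subcomplex lies in a cone.
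\end{proof}

\subsection{Proof of Proposition \ref{prop:thin}}

The subdivision of $N_\bullet$ is the nerve of the twisted arrow category of $\Cob$. Its objects are the morphisms of $\Cob$, and an arrow $w_0\to w$ is a factorization $w=w''\circ w_0\circ w'$. The subdivision of $T_\bullet$ is the nerve of the full subcategory of thin objects. By Quillen's Theorem A \cite{Qu73}, it suffices to show that for each $w$ the category of thin objects over $w$ has contractible classifying space.

The nerve of this category is the subdivision of a simplicial space $Z_\bullet$, where $Z_p$ is the space of factorizations of $w$ into $p+2$ morphisms, the middle $p$ of which form a thin chain. Let $W$ be the union of the pieces of $w$. By Section \ref{sec:families}, a point of $Z_p$ is a sequence of regions $A_0\subset\dots\subset A_p$ in $W$ such that
\begin{itemize}
\item[-] each $\Fr A_i$ is a union of standard spheres, cooriented out of $A_i$;
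\item[-] any two of these standard spheres are equal or disjoint;
\item[-] the manifold $\ol{A_p\setminus A_0}$ is thin.
\end{itemize}
Declare such a sequence related to a simplex $B_0<\dots<B_q$ of $\DD(W)$ if $A_p\subset\Int B_0$ and $\ol{B_q\setminus A_0}$ is thin. This relation is open and passes to faces. We check the two conditions of Lemma \ref{lm:discrete}.

Fix $A_0\subset\dots\subset A_p$. A small regular neighborhood $B$ of $A_p$ is a related vertex, because adding collars preserves thinness. If $B$ is small enough, it can be placed in front of each of finitely many related simplices. So every finite subcomplex of related simplices lies in a cone, which proves (i).

Now fix $B_0<\dots<B_q$. In finitely many compact families of related sequences, the regions $A_p$ stay in a compact subset of $\Int B_0$. Push $\Fr B_0$ slightly into $B_0$, and use Proposition \ref{prop:known}a) to make it standard. We get a region $A\subset\Int B_0$ which contains the compact subset in its interior and differs from $B_0$ by collars. It is a related point of $Z_0$, and it can be appended to all the sequences in our families. This again gives a cone, and proves (ii).

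Thus $|Z_\bullet|\simeq|\DD(W)|$, which is contractible by Lemma \ref{lm:regions}. \qed

\section{Cancellation of thin chains}\label{sec:cancel}

Put $\mathcal I=\coprod_PB\Cont(P)$, with $P$ as in Theorem \ref{thm:general}. This is the moduli space of closed thin pieces.

\begin{prop}\label{prop:cancel}
There is an equivalence $|T_\bullet|\simeq Q(S^1\wedge\mathcal I_+)$.
\end{prop}

\subsection{The weight filtration}

A chain defines a graph, with pieces as vertices and strands as edges, some of which have loose ends. We speak of the components of a chain in this sense. The graph of a connected thin chain is a tree, since a cycle would give a non-separating sphere. Moreover, at most one of its pieces has a capping different from $S^3$.

We define the {\em weight} of a connected thin chain to be $-1$ if the chain consists of one closed piece. Otherwise it is the total number of boundary spheres of those pieces which are not balls. When the weight is positive, these pieces and the strands between them form a subtree, called the {\em core}. The core does not remember the levels. A boundary sphere of a piece of the core is {\em free} if its strand is not in the core. Such a strand leads either to a ball or to a loose end.

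\begin{lemma}\label{lm:weight}
Let $c$ be a connected thin chain of weight $m>0$.
\begin{itemize}
\item[(i)] The core of $c$ has a free sphere.
\item[(ii)] If a simplicial operator deletes a piece of the core, or glues it to another piece, then all components of the result have weight less than $m$. Otherwise the result is connected and has the same core.
\end{itemize}
\end{lemma}

\begin{proof}
(i) This is clear if the core has one piece. If it has more, then it has at least two leaves, and one of them is a punctured $S^3$. This leaf is not a ball, so it has at least two boundary spheres. Only one of them is joined to the rest of the core.

(ii) Deleting a piece of the core lowers the sum which defines the weight. Suppose that a subtree of $r\geq2$ pieces is glued, of which $r'\geq1$ belong to the core and contribute $m'$ to the weight. The new piece has
$$m'+(r-r')-2(r-1)<m'$$
boundary spheres. If neither of these things happens, then the operator only deletes some balls, which are leaves of the tree.
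\end{proof}

A connected chain of weight $0$ is a single strand, each end of which is loose or lies on a ball. An operator sends it to a chain of the same kind, to the closed piece $S^3$, or to the empty chain. Therefore the thin chains all of whose components have weight at most $m$ form a simplicial $E_\infty$-subspace $T^m_\bullet$, and
$$T_\bullet^{-1}\subset T_\bullet^0\subset T_\bullet^1\subset\cdots,\qquad \bigcup_m T^m_\bullet=T_\bullet.$$

Let $G^m_p$ be the moduli space of connected thin $p$-chains of weight $m$, with a disjoint base point added. We make $G^m_\bullet$ a pointed simplicial space by sending a chain to the base point whenever its image under an operator has no component of weight $m$.

\begin{lemma}\label{lm:graded}
The space $|G^m_\bullet|$ is contractible for $m\geq0$, while $|G^{-1}_\bullet|\simeq S^1\wedge\mathcal I_+$.
\end{lemma}

\begin{proof}
The sets of levels $\{0,\dots,p+1\}$, with the operators \eqref{eq:levels}, form the simplicial interval $\Delta^1$. The two extreme levels form its boundary. A chain of weight $-1$ is a closed thin piece together with a non-extreme level, which gives the claim for $m=-1$.

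Let $m\geq0$. By Lemma \ref{lm:pieces}(i) and Proposition \ref{prop:known}d), the moduli space of balls with outgoing boundary is contractible, and so is that of balls with incoming boundary. Hence we do not change the homotopy type of $G^m_p$ if we remember only the level of each ball.

For $m=0$, all that is left is the pair of levels of the two ends of the strand. So $|G^0_\bullet|$ is equivalent to the triangle $\{0\leq s\leq t\leq1\}$ with the side $\{s=t\}$ collapsed, which is contractible.

For $m>0$, fix a core $\tau$. A chain with this core is determined by the levels of the pieces of $\tau$, together with the level of the far end of the strand at each free sphere. The far end is loose if its level is extreme, and lies on a ball otherwise. Introduce a coordinate $t_v\in[0,1]$ for each piece $v$ of $\tau$, and a coordinate $t_e\in[0,1]$ for each far end $e$. Let $\Pi$ be the polytope defined by requiring that the coordinates do not decrease along any strand. Let $\Pi'\subset\Pi$ be the set where either $t_v\in\{0,1\}$ for some piece $v$, or the two ends of some strand have equal coordinates.

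By Lemma \ref{lm:weight}(ii), the choices of levels for $\tau$, with the base point, form a simplicial set whose realization is $\Pi/\Pi'$. Consequently
$$|G^m_\bullet|\simeq\bigvee_\tau E\mathrm{Aut}(\tau)_+\wedge_{\mathrm{Aut}(\tau)}(\Pi/\Pi'),$$
where $\tau$ runs over the isomorphism classes of cores of weight $m$.

It remains to contract $\Pi/\Pi'$; the contraction need not be equivariant. By Lemma \ref{lm:weight}(i) there is a far end $e$, joined to some piece $v$. Move $t_e$ linearly to $t_v$, keeping all other coordinates fixed. Since $t_e$ enters the condition for only one strand, this homotopy preserves both $\Pi$ and $\Pi'$. At its end all of $\Pi$ is mapped into $\Pi'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cancel}}

Each space $|T^m_\bullet|$ is connected. For $m=-1$ it has one vertex, and for $m\geq0$ any finite set is joined to the empty set by a union of balls. Being a connected $E_\infty$-space, $|T^m_\bullet|$ is the infinite loop space of a connective spectrum $E^m$. Group completion commutes with realization, so $E^m$ is the realization of the spectra associated with the $E_\infty$-spaces $T^m_p$.

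A chain is uniquely the union of its components. Hence $T^m_p$ is the free $E_\infty$-space on the pointed space $G^{-1}_p\vee\dots\vee G^m_p$. By the Barratt--Priddy--Quillen--Segal theorem \cite{Se74}, its spectrum is the suspension spectrum of this wedge.

Discarding all components of weight less than $m$ gives a map from $T^m_\bullet$ to the free $E_\infty$-space on $G^m_\bullet$. It is a map of simplicial $E_\infty$-spaces by the definition of $G^m_\bullet$, and it is trivial on $T^{m-1}_\bullet$. In each degree we get a split cofiber sequence of spectra, and after realization a cofiber sequence
$$E^{m-1}\longrightarrow E^m\longrightarrow\Sigma^\infty|G^m_\bullet|.$$
Lemma \ref{lm:graded} now shows that $E^{-1}\simeq\Sigma^\infty(S^1\wedge\mathcal I_+)$, and that all the inclusions $|T^{m-1}_\bullet|\to|T^m_\bullet|$ with $m\geq0$ are equivalences. The proposition follows by taking the union. \qed

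\section{Filling in boundary spheres}\label{sec:holes}

\subsection{Gluing operators}

For a finite set $S$, let $L(S)$ be the moduli space of pieces with one outgoing sphere, the {\em exit}, and with incoming spheres, the {\em holes}, labeled by $S$. For $M\in\CC$ let $\mu_M:L(S)\to L(S)$ be the map which glues to the exit a piece with capping $M$, one hole and one exit. Take a sequence $M_1,M_2,\dots$ as in Theorem \ref{thm:general}, and let $L_\infty(S)$ be the telescope of the maps $\mu_{M_1},\mu_{M_2},\dots$.

The space $L(S)$ is the space of morphisms of $\Cob^+$ from $S$ to a one-point set, except that for $|S|=1$ the latter also contains the identity. This extra point does not affect the telescope. Thus $L_\infty$ is a contravariant functor on $\Cob^+$, and is a sequential homotopy colimit of representable functors.

\begin{prop}\label{prop:holes}
Every morphism of $\Cob^+$ acts on $L_\infty$ by an integral homology equivalence.
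\end{prop}

Fix $k$ and write $H(S)=H_k(L_\infty(S);\Z)$. We need the following operators:
\begin{itemize}
\item[-] $\gamma_i:H(S\sqcup\{i\})\to H(S)$ fills the hole $i$ with a ball;
\item[-] $\beta_i:H(S)\to H(S\sqcup\{i\})$ glues a three times punctured $S^3$ to the exit, creating a new exit and the hole $i$;
\item[-] $\alpha_i:H(S\sqcup\{i\})\to H(S)$ glues a three times punctured $S^3$ both to the exit and to the hole $i$, creating a new exit.
\end{itemize}
The homotopy class of a gluing map depends only on the isomorphism class of the manifold being glued on. By Lemma \ref{lm:pieces}(i), an identity between such maps can therefore be checked by comparing the components of the glued manifolds, their cappings and their boundary spheres.

In this way we see that the maps $\mu_M$ commute up to homotopy with one another and with the three gluings above, so all the operators are defined on $H$. We also have $\mu_{M\#M'}=\mu_M\mu_{M'}$. Since each prime manifold in $\CC$ other than $S^3$ occurs infinitely often in the telescope, every $\mu_M$ is invertible on $H(S)$, and $\mu_{S^3}=1$. Put $h=\mu_{S^1\times S^2}$. Then
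\begin{equation}\label{eq:relations}
\gamma_i\beta_i=1,\qquad \alpha_i\beta_i=h,
\end{equation}
and any two of the operators $\alpha,\beta$ with different indices commute.

\subsection{Classes with many holes}

Let $I=\{1,\dots,n\}$ be disjoint from $S$.

\begin{lemma}\label{lm:polynomial}
If $n>2k$, then $H(S\sqcup I)$ is the sum of the images of the operators $\beta_i$, $i\in I$.
\end{lemma}

\begin{proof}
We use the following facts about the ordered configuration spaces $\Conf_n$ of the interior of a connected manifold of dimension at least $2$ with a chosen boundary component, see \cite[Section 6.4]{CEF15} and \cite{MiW19}. The operators which forget the $i$-th point and put it back near this component are commuting idempotents on $H_a(\Conf_n;\Z)$. Moreover, this group is spanned by classes obtained from configurations of at most $2a$ points by adding the remaining points near the boundary. Such a class is fixed by the idempotents of all the added points.

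Let $X$ be a piece in $L(S)$ and $G=\Cont_\p(X)$. Let $E(X)$ be the space of $n$-tuples of disjoint standard balls $D_-$ in the interior of $X$. The part of $L(S\sqcup I)$ which gives $X$ when the holes in $I$ are filled is the homotopy quotient $E(X)_{hG}$.

Glue a twice punctured $S^3$ to the exit of $X$, and call the result $X'$. The inclusion $E(X)\to E(X')$ is $G$-equivariant, and is an equivalence by Proposition \ref{prop:known}b). There is a second equivariant map $E(X)\to E(X')$, which replaces the $i$-th ball by a fixed ball in $X'\setminus X$. Composing it with the inverse of the first, we get an operator $\varepsilon_i$ on $H_*(E(X))$, on $H_*(E(X)_{hG})$, and on the Serre spectral sequence of $E(X)_{hG}\to BG$. Under the map to $H(S\sqcup I)$ it corresponds to $\beta_i\gamma_i$. Put
$$\pi=(1-\varepsilon_1)\cdots(1-\varepsilon_n).$$

Again by Proposition \ref{prop:known}b), the space $E(X)$ is equivalent to a principal $(S^1)^n$-bundle over $\Conf_n$. The operator $\varepsilon_i$ acts on the term
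$$H_a(\Conf_n)\otimes H_b((S^1)^n)$$
of the spectral sequence of this bundle as the product of the $i$-th idempotent and of the map which collapses the $i$-th circle. These operators commute. If $a+b\leq k$, then $n>2a+b$, so this term is spanned by elements each of which is fixed by some $\varepsilon_i$. Hence $\pi$ vanishes on it.

It follows that $\pi$ is nilpotent on $H_j(E(X))$ for $j\leq k$. By the spectral sequence over $BG$, it is then nilpotent on $H_k(E(X)_{hG})$. Expanding an identity $\pi^r=0$, we write the identity operator as a linear combination of non-empty products of the $\varepsilon_i$. So every class in $H_k(L(S\sqcup I))$ maps into the sum of the images of the $\beta_i$. This holds at every stage of the telescope, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:holes}}

We first show that $\alpha_1:H(S\sqcup\{1\})\to H(S)$ is injective. Take $n>2k$, and let
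$$s:H(S\sqcup\{1\})\longrightarrow H(S\sqcup I)$$
be the operator which glues into the hole $1$ a copy of $D_-$ with $n$ holes.

The operator $s$ is injective. Indeed, $\gamma_2\cdots\gamma_ns$ replaces the ball which fills the hole $1$ by a smaller standard ball inside it. We can take the smaller ball to be the image of $D_-$ under the contracting flow, and then this map is homotopic to the identity.

For each $i\in I$ we have
\begin{equation}\label{eq:frobenius}
\alpha_i\,s=\Big(\prod_{j\in I\setminus\{i\}}\beta_j\Big)\,\alpha_1.
\end{equation}
In fact, each side glues one punctured $S^3$ to the exit and to the hole $1$, and creates a new exit and the holes $I\setminus\{i\}$.

Now consider the operator
$$\rho=\prod_{i\in I}\big(1-h^{-1}\beta_i\alpha_i\big)$$
on $H(S\sqcup I)$. Its factors commute, and the $i$-th factor vanishes on the image of $\beta_i$ by \eqref{eq:relations}. Hence $\rho=0$ by Lemma \ref{lm:polynomial}. On the other hand, if $\alpha_1x=0$, then \eqref{eq:frobenius} gives $\alpha_isx=0$ for all $i$. Thus $sx=\rho sx=0$, and so $x=0$.

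Since $\alpha_1\beta_1=h$ is invertible, $\alpha_1$ is an isomorphism. By \eqref{eq:relations}, so are $\beta_1$ and $\gamma_1$. This is true for every $S$.

Finally, let $f:S\to S'$ be a morphism of $\Cob^+$, and consider the composition
$$H(\varnothing)\xrightarrow{\ \prod\beta_i\ }H(S')\xrightarrow{\ f^*\ }H(S)\xrightarrow{\ \prod\gamma_i\ }H(\varnothing).$$
The manifold which it glues to the exit is connected, because every piece of $f$ has an outgoing sphere. So the composition equals $\mu_M$ for some $M\in\CC$, and is invertible. The first and the last arrows are isomorphisms, and hence so is $f^*$. \qed

\section{Proof of the main theorems}\label{sec:proof}

We apply the group completion argument of \cite{MS76,Ti97}. It states that if a functor $F$ from a category $\mathcal A$ to spaces takes all morphisms to integral homology equivalences, then for each object $a$ the map from $F(a)$ to the homotopy fiber of $\hocolim F\to B\mathcal A$ over $a$ is an integral homology equivalence, see \cite[Proposition 7.1]{GMTW09}.

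Proposition \ref{prop:holes} allows us to take $F=L_\infty$, on the opposite of $\Cob^+$. A representable functor has contractible homotopy colimit, and hence so does $L_\infty$. We obtain a homology equivalence
$$L_\infty(\varnothing)\longrightarrow\Omega|N^+_\bullet|.$$
By Propositions \ref{prop:positive}, \ref{prop:thin} and \ref{prop:cancel},
$$|N^+_\bullet|\simeq|N_\bullet|\simeq|T_\bullet|\simeq Q(S^1\wedge\mathcal I_+),$$
so the target is $Q(\mathcal I_+)$.

We have $L(\varnothing)\simeq\coprod_{M\in\CC}B\Cont_\p(M^\circ)$, and the maps $\mu_{M_n}$ are induced by extension by the identity. Therefore the homotopy colimit in Theorem \ref{thm:general} is one path component of $L_\infty(\varnothing)$. It is mapped by a homology equivalence to one component of $Q(\mathcal I_+)$, and every such component is equivalent to $Q_0(\mathcal I_+)$. This proves Theorem \ref{thm:general}.

The class $\{W_g\}_{g\geq0}$ is saturated, by the smooth prime decomposition theorem and Proposition \ref{prop:known}a),\,c). Its only irreducible member is $S^3$, and for this class $\mathcal I\simeq BU(2)$ by \eqref{eq:U2}. Taking $M_n=S^1\times S^2$ for all $n$, we get Theorem \ref{thm:main}. \qed

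\end{document}
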